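\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\id}{\mathrm{id}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{notation}{Notation}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Classical Li\'enard systems with\\ superpolynomially many limit cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L(d)$ be the supremum of the numbers of limit cycles of the classical Li\'enard systems $\dot x=y-F(x)$, $\dot y=-x$, where $F$ is a real polynomial of degree $d$. In the thirteenth problem of his list, Smale singled out this family as a test case for a polynomial bound in Hilbert's 16th problem. We prove that no such bound exists: there is a constant $c>0$ such that
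$L(d)\ge d^{\,c\sqrt{\log d}/\log\log d}$ for all large $d$. We construct a short arithmetic formula with many changes of sign and obtain it as the leading term of the difference of two compositions of transition maps. These compositions are realized on the two sides of the singular point, and the orbits are closed by means of the Borsuk--Ulam theorem.
\medskip

\noindent{\bf Keywords:} limit cycle, Li\'enard system, Hilbert's 16th problem, Smale's 13th problem, transition map, Lie bracket.
\end{abstract}

\section{Introduction}

The subject of this article is the family of classical Li\'enard systems
$$
\frac{dx}{dt}=y-F(x),\qquad \frac{dy}{dt}=-x, \eqno(S_F)
$$
where $F\in\R[x]$. A limit cycle is an isolated periodic orbit. We write $L(d)$ for the supremum of the numbers of limit cycles of the systems $(S_F)$ with $\deg F=d$. We write $H(d)$ for the same supremum over all planar polynomial systems of degree at most $d$.

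The second part of Hilbert's 16th problem asks for $H(d)$. It is the motivation for much of the global theory of polynomial systems, for instance for the classification of quadratic systems near infinity by Schlomiuk and Vulpe \cite{SV}. Smale \cite[Problem 13]{Sm} asked whether $H(d)\le d^{\,q}$ for a universal constant $q$. He proposed the systems $(S_F)$ as the class on which to test this question first. Their geometry is very restricted. There is a single finite singular point, all limit cycles form one nest, and each of the two coordinates has exactly one maximum and one minimum along a cycle.

Lins, de Melo and Pugh \cite{LMP} showed that $L(d)\ge\lfloor (d-1)/2\rfloor$ and conjectured equality. Equality holds for $d\le4$ (cf. \cite{LMP}, \cite{LL}), and a proof for $d=5$ is given in the preprint \cite{O2}. The conjecture was disproved for $d=7$ by Dumortier, Panazzolo and Roussarie \cite{DPR} and for all $d\ge6$ by De Maesschalck and Dumortier \cite{DD}. The best published lower bound known to us for large $d$ is $L(d)\ge d-2$, due to De Maesschalck and Huzak \cite{DH}. In the other direction, Ilyashenko and Panov \cite{IP} gave for odd $d$ an upper bound which depends on the size of the coefficients. The finiteness of $H(d)$ is announced in \cite{O1}; we do not use it.

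For general systems, the classical lower bound of order $d^2\log d$ is due to Christopher and Lloyd \cite{CL}. Recently Liu, Qin and Sun \cite{LQS} obtained the order $d^{2.22}$ and Lundberg \cite{Lu} obtained the order $d^4$. The first of these recent constructions uses a polycycle with many saddles, and the second uses a speed factor depending on both variables. Neither is available for $(S_F)$.

Our goal is to answer Smale's question for Li\'enard systems in the negative. We prove (Theorem \ref{th:main}) that for some $c>0$ and all large $d$
\begin{equation}\label{eq:main}
L(d)\ \ge\ \exp\left(c\,\frac{(\log d)^{3/2}}{\log\log d}\right).
\end{equation}
Since $H(d)\ge L(d)$, this also exceeds the bounds quoted above for general systems.

Several ideas in the proof have antecedents. Extracting the digits of a parameter by nested optimizations with widely separated weights goes back to the work on parametric shortest paths by Carstensen \cite{Ca} and by Mulmuley and Shah \cite{MS}. For the relation of such questions to arithmetic formulas and real zeros see Koiran \cite{Ko} and Hrube\v s and Yehudayoff \cite{HY}. Evaluating a formula by commutators is an idea of Ben-Or and Cleve \cite{BC}. The closest work on limit cycles is \cite{LQS}, where the cycles come from the first variation of a long composition of maps of the line. That construction uses inverse maps freely. Along an orbit of $(S_F)$ the function $y$ is monotone in each of the half-planes $x>0$ and $x<0$, and we have to do without inverses. For this we use Prouhet--Tarry--Escott patterns, in the spirit of Dud\'\i k and Schulman \cite{DS}. Apart from classical theorems, everything we need is proved below.

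The plan of the article is the following.

In \S2 we construct a Laurent polynomial in one variable which is given by a short formula and has many changes of sign.

In \S3 we define elementary transition maps. We show that the leading terms of differences of their compositions can be added and multiplied at a controlled cost.

In \S4 we combine these two constructions. The result is a family of compositions parametrized by the sphere $S^2$, in which the graphs of any two antipodal members cross many times.

In \S5 we realize this family, up to an affine map and a small error, by the half-return maps of Li\'enard systems.

In \S6 we remove the affine ambiguity, and state and prove the main theorem.

\section{Short formulas with many changes of sign}

\begin{notation}\label{not:par}
Let $g\ge2$ be an integer and let $q\ge2$ be an even integer. We put
$$
n=g^2,\qquad Q=4q,\qquad M=n^{g+1},\qquad \Lambda=16MQ^n .
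$$
\end{notation}

\begin{definition}
Let $\cF_0$ be the set of monomials $cx^k$ with $c\in\R$, $k\in\Z$ and $|k|\le\Lambda^{2n+1}$. Let $\cF_{i+1}$ be the set of sums of at most $q$ products, each having at most $n+1$ factors from $\cF_i$.
\end{definition}

Clearly $\cF_i\subset\cF_{i+1}$. This section is devoted to the following statement.

\begin{proposition}\label{pr:formula}
There are a sum $\Phi$ of at most $(2gMq+1)^g$ elements of $\cF_{g+2}$ and $q^n$ positive numbers, in increasing order, at which $\Phi$ takes nonzero values of alternating signs.
\end{proposition}

For fixed $g$ and large $q$ the formula has size $O(q^{2g+2})$, while the number of points is $q^{g^2}$.

\subsection{An expression which reads digits}

By an {\it expression} we mean a formula built by sums and maxima from affine functions of real variables $t,z_1,\dots,z_g$. The indices of $z$ are read modulo $g$. A {\it term} of an expression is obtained by keeping one option in each outermost maximum, then one option in each maximum which is left, and so on. Terms are affine functions, labelled by the choices made. The value of the expression at a point is the largest value of a term.

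Consider the following linear forms in $t$ and in auxiliary variables $s_1,\dots,s_n$. For $1\le j\le n$ put $K_j=\Lambda^{2(n-j)}$ and
$$
r_j=Q^jt-\sum_{k<j}Q^{j-k}s_k,\qquad \pi_j=K_j(\Lambda r_j-s_j),
$$
$$
\alpha_j=\sum_{i<j,\ i\equiv j\ (\mathrm{mod}\ g)}\pi_i,\qquad \beta_j=\alpha_j+K_j\Lambda r_j .
$$
The form $\alpha_j$ involves $s_k$ only for $k\le j-g$. We write
$$
\alpha_j=\alpha_{j0}t+\sum_{k=1}^{j-g}\alpha_{jk}s_k,\qquad
\beta_j=\beta_{j0}t+\sum_{k=1}^{j}\beta_{jk}s_k\qquad(\beta_{jj}=0).
$$
All coefficients are integers. Since $K_i\le K_k\Lambda^{-2}$ for $i>k$, we have
\begin{equation}\label{eq:coef}
|\alpha_{jk}|,\ |\beta_{jk}|\le K_k\Big(1+\frac{nQ^n}{\Lambda}\Big)\le2K_k\quad(k\ge1),\qquad
|\alpha_{j0}|,\ |\beta_{j0}|\le nQ^n\Lambda^{2n-1}.
\end{equation}
Define positive integers $M_n,\dots,M_1$ by
\begin{equation}\label{eq:Mj}
M_j=n-j+1+\sum_{i=j+g}^nM_i .
\end{equation}
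By induction on $k$ we have $M_j\le n+n^2+\dots+n^k$ for $j>n-kg$. Hence $M_j\le M$ for all $j$.

We now define expressions $R_j[a]$, which depend on a real number $a$, and expressions $S_j$ and $E$. All maxima are taken over $u\in\{0,1,\dots,q-1\}$:
\begin{align*}
R_j[a]&=\max_u\Big\{au-\tfrac12K_j\Lambda u^2+u(z_j-\alpha_{j0}t)+\sum_{k=1}^{j-g}R_k[-u\alpha_{jk}]\Big\},\\
S_j&=\max_u\Big\{-\tfrac12M_jK_ju^2+M_ju(\beta_{j0}t-z_j)+\sum_{k=1}^{j}R_k[M_ju\beta_{jk}]\Big\},\\
E&=S_1+\dots+S_n .
\end{align*}
The variables $s_k$ do not occur in these expressions. By \eqref{eq:Mj}, in forming any term of $E$ one meets exactly $M_j$ expressions of the form $R_j[\,\cdot\,]$.

To each $s\in\{0,\dots,q-1\}^n$ we attach the point
\begin{equation}\label{eq:point}
t(s)=\sum_{k=1}^ns_kQ^{-k},\qquad z_j(s)=\sum_{1\le i\le n,\ i\equiv j\ (\mathrm{mod}\ g)}\pi_i(t(s),s).
\end{equation}
The role of $R_j$ is to read the digit $s_j$ at this point. The role of $S_j$ is to cancel the dependence on $z$ which the copies of $R_j$ introduce.

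\begin{lemma}\label{lm:digits}
At the point \eqref{eq:point} the expression $E$ has exactly one term of largest value. It is obtained by choosing $u=s_j$ in $S_j$ and in every copy of $R_j$, for all $j$. This term does not depend on $z_1,\dots,z_g$.
\end{lemma}

\begin{proof}
We evaluate all forms and expressions at $s$ and at the point \eqref{eq:point}. Then
$$
0\le r_j-s_j\le\frac{q-1}{Q-1}<\frac14 .
$$
Hence $|\pi_i|\le K_i\Lambda q$. The number $\rho_j=z_j-\alpha_j-\pi_j$ is a sum of some of the $\pi_i$ with $i>j$, so $|\rho_j|\le nqK_j/\Lambda\le K_j/16$. We shall use the fact that if $|\xi-s_j|<1/2$, then $u=s_j$ is the only integer which maximizes $u\xi-u^2/2$.

We claim that for $|a|\le2MqK_j$ the outer maximum in $R_j[a]$ is attained only at $u=s_j$, and that $R_j[a]=as_j+C_j$ with $C_j$ independent of $a$. Suppose this is known for smaller indices. By \eqref{eq:coef} it applies to all the expressions $R_k[-u\alpha_{jk}]$. Up to a constant independent of $a$ and $u$, option $u$ therefore has the value
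$$
u(a+z_j-\alpha_j)-\tfrac12K_j\Lambda u^2=K_j\Lambda\big(u\xi-\tfrac12u^2\big),\qquad
\xi=r_j+\frac1\Lambda\Big(\frac{a+\rho_j}{K_j}-s_j\Big).
$$
As $|\xi-r_j|\le4Mq/\Lambda\le1/4$, the claim follows.

By \eqref{eq:coef} the claim also applies to the expressions $R_k[M_ju\beta_{jk}]$. Up to a constant, option $u$ of $S_j$ has the value
$$
M_ju(\beta_j-z_j)-\tfrac12M_jK_ju^2=M_jK_j\big(u\xi-\tfrac12u^2\big),\qquad \xi=s_j-\rho_j/K_j .
$$
So again $u=s_j$ is the only maximizer. This proves the first two assertions.

In the resulting term each of the $M_j$ copies of $R_j$ contributes $s_jz_j$, and the outer option of $S_j$ contributes $-M_js_jz_j$. These contributions cancel.
\end{proof}

\subsection{Proof of Proposition \ref{pr:formula}}

Let $T>1$. In $E$ replace each maximum by a sum, each sum by a product, and each affine function $c+kt+mz_j$ by the monomial $T^cx^kZ_j^m$. In addition, give option $u$ of $S_n$ the sign $(-1)^u$. We obtain a Laurent polynomial $\widetilde E(x,Z_1,\dots,Z_g)$. Its expansion, before like monomials are collected, has one monomial for each term of $E$. Let $\Phi(x)$ be the sum of those monomials which do not contain $Z_1,\dots,Z_g$.

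At $x=T^{t(s)}$ each monomial of $\Phi$ equals $\pm T^{v}$, where $v$ is the value of the corresponding term at the point \eqref{eq:point}. By Lemma \ref{lm:digits} exactly one of them has the largest exponent $v$, and its sign is $(-1)^{s_n}$. Fix $T$ so large that $\Phi(T^{t(s)})$ has the sign $(-1)^{s_n}$ for every $s$. The numbers $t(s)$ increase in the lexicographic order of $s$. Since $q$ is even, these signs alternate.

It remains to bound the size of $\Phi$. Give positive numerical values to $Z_1,\dots,Z_g$. By \eqref{eq:coef} the exponents of $x$ in the monomials we substituted are at most $Mq\,nQ^n\Lambda^{2n-1}\le\Lambda^{2n+1}$ in modulus. So $R_j[a]$ becomes an element of $\cF_{\lceil j/g\rceil}\subset\cF_g$, and $S_j$ becomes an element of $\cF_{g+1}$. Any real multiple of $\widetilde E$ then lies in $\cF_{g+2}$.

The exponents of each $Z_j$ in $\widetilde E$ are at most $gMq$ in modulus. A Vandermonde system gives real numbers $\gamma_\nu$, $1\le\nu\le2gMq+1$, such that $\sum_\nu\gamma_\nu\nu^m$ equals $1$ for $m=0$ and equals $0$ for $0<|m|\le gMq$. Therefore
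$$
\Phi(x)=\sum_{\nu_1,\dots,\nu_g}\gamma_{\nu_1}\cdots\gamma_{\nu_g}\,\widetilde E(x,\nu_1,\dots,\nu_g),
$$
and the proposition is proved. \qed

\section{Compositions of transition maps without inverses}

\subsection{Elementary maps and words}

Fix an integer $P\ge1$. In this section $y$ is a complex variable in the half-plane $\Omega=\{\operatorname{Re}y>0\}$. The symbols $O$ and $o$ are uniform on compact subsets of $\Omega$. All functions are holomorphic in $y$, so such estimates may be differentiated.

\begin{definition}
Let $p\in\{1,\dots,P\}$, $b\in[0,1]$ and $w\ge0$. The elementary map $U_{p,b,w}$ is the map $y(-\infty)\mapsto y(+\infty)$ defined by the solutions of
\begin{equation}\label{eq:elem}
\frac{dy}{d\sigma}=-\frac{w}{by+1-b+\sigma^{2p}},\qquad \sigma\in\R,
\end{equation}
which stay in a compact subset of $\Omega$. A word of length $\ell$ is a composition of $\ell$ elementary maps. Inverses are not allowed.
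\end{definition}

On a compact subset of $\Omega$ the right-hand side of \eqref{eq:elem} and its derivative in $y$ are $O(w/(1+\sigma^2))$, uniformly in $b$. By Picard iteration $U_{p,b,w}$ is defined there for small $w$, is holomorphic in $y$, and is continuous in $(y,b,w)$. It is real and increasing for real $y$. Moreover, uniformly in $b$,
\begin{equation}\label{eq:first}
U_{p,b,w}(y)=y-c_p\,w\,(by+1-b)^{\frac1{2p}-1}+O(w^2),\qquad c_p=\int_\R\frac{d\sigma}{1+\sigma^{2p}} .
\end{equation}

\begin{definition}
A small word $A_\ve$ is a word whose exponents $p$ are fixed and whose parameters $b,w$ are continuous functions of $\ve\in[0,\ve_0]$, with $w=O(\ve)$. For positive integers $\ell$ and $e$ we denote by $\cC(\ell,e)$ the set of holomorphic functions $f$ on $\Omega$ for which there are small words $A_\ve,B_\ve$ of length at most $\ell$ with
$$
B_\ve-A_\ve=\ve^ef+o(\ve^e)\qquad(\ve\to0).
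$$
We then say that the pair $(A,B)$ represents $f$.
\end{definition}

A small word satisfies $A_\ve=\id+O(\ve)$ and $A_0=\id$.

\begin{lemma}\label{lm:linear}
(i) The set $\cC(\ell,e)$ increases with $\ell$ and with $e$, and is closed under multiplication by real numbers.

(ii) $\cC(\ell_1,e)+\cC(\ell_2,e)\subset\cC(\ell_1+\ell_2,e)$.

(iii) The set $\cC(8,8)$ contains the functions $y^{1/(2p)-1}$, $1\le p\le P$, and the real polynomials of degree at most $3$.
\end{lemma}

\begin{proof}
(i) To pass from $e$ to $e_1>e$, replace $\ve$ by $\ve^{e_1/e}$. To multiply by a positive number, rescale $\ve$. To change the sign, exchange the two words. Two empty words represent $0$.

(ii) If $(A,B)$ and $(\tilde A,\tilde B)$ represent $f$ and $h$, then $(A\circ\tilde A,B\circ\tilde B)$ represents $f+h$.

(iii) For the powers, compare $U_{p,1,\ve}$ with the empty word. Now let $0\le k\le3$. Consider the elementary maps with $p=1$, $b=j\ve$, $w=\binom kj\ve^{k+1}$, for $j=0,\dots,k$. Compose those with even $j$ into $A_\ve$ and those with odd $j$ into $B_\ve$. By \eqref{eq:first},
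$$
B_\ve-A_\ve=c_1\ve^{k+1}\sum_{j=0}^k(-1)^j\binom kj\big(1+j\ve(y-1)\big)^{-1/2}+O(\ve^{2k+2}).
$$
The sum is a finite difference of order $k$. So the right-hand side is a nonzero multiple of $\ve^{2k+1}(y-1)^k$, up to $O(\ve^{2k+2})$. Thus $(y-1)^k\in\cC(2,7)$, and we apply (i) and (ii).
\end{proof}

\subsection{Brackets and products}

We write $[f,h]=fh'-f'h$. The next lemma replaces the usual commutator.

\begin{lemma}\label{lm:bracket}
There is an absolute constant $C_1\in\mathbb N$ such that if $f,h\in\cC(\ell,e)$, then $[f,h]\in\cC(2C_1e^3\ell,\,2e)$.
\end{lemma}

\begin{proof}
{\it Step I. Choice of two patterns.} We use the pigeonhole argument of Bloch and P\'olya \cite{BP}. Let $m=C_1e^3$. For $a=(a_0,\dots,a_{m-1})\in\{0,1\}^m$, the vector of moments $\sum_ia_ii^k$, $0\le k\le e$, takes at most $(m^{e+1}+1)^{e+1}$ values. If $C_1$ is large, this is less than $2^m$ for every $e\ge1$.

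Subtracting two sequences with equal moments, we get a nonzero polynomial $\chi(X)$ of degree less than $m$, with coefficients in $\{0,\pm1\}$, which is divisible by $(X-1)^{e+1}$. After dividing by $\pm X^k$ we may assume $\chi(0)=1$. Write
$$
\chi(X)=\sum_{i=0}^{m-1}(a_i^+-a_i^-)X^i,\qquad a^\pm\in\{0,1\}^m,\quad a_0^+=1,\quad a_0^-=0 .
$$
Since $\chi(1)=0$, the patterns $a^+$ and $a^-$ contain the same number $\mu$ of ones.

{\it Step II. The two words.} Let $(A,B)$ represent $f$ and let $(\tilde A,\tilde B)$ represent $h$. We omit $\ve$ and write composition as a product. Put
$$
D=\tilde AA,\qquad \varphi=A^{-1}B=\id+u,\qquad \psi=\tilde B\tilde A^{-1}.
$$
Then $u=\ve^ef+o(\ve^e)$ and $\psi=\id+\ve^eh+o(\ve^e)$. For $a\in\{0,1\}^m$ let
$$
W_a=(D\varphi^{a_{m-1}})\cdots(D\varphi^{a_1})\,(\psi D\varphi^{a_0}).
$$
Each factor in parentheses is one of $\tilde AA$, $\tilde AB$, $\tilde BA$, $\tilde BB$. Hence $W_a$ is a small word of length at most $2m\ell$.

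{\it Step III. Their difference.} Write $D^{-i}\varphi D^i=\id+u_i$ and $D^{-1}\psi D=\id+v$. Then $u_i=\ve^ef+o(\ve^e)$, $v=\ve^eh+o(\ve^e)$ and
$$
D^{-m}W_a=(\id+u_{m-1})^{a_{m-1}}\cdots(\id+u_1)^{a_1}(\id+v)(\id+u_0)^{a_0}.
$$
For $a=a^\pm$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
D^{-m}W_a=\id+v+\sum_ia_iu_i+\ve^{2e}\Big\{\binom\mu2ff'+a_0fh'+(\mu-a_0)f'h\Big\}+o(\ve^{2e}).
\end{equation}

Consider the linear operator $\mathcal Tu=(u\circ D)/D'$. The second derivative of $D^{-i}$ is $O(\ve)$, so
$$
u_i=D^{-i}\circ(D^i+u\circ D^i)-\id=\mathcal T^iu+O(\ve^{2e+1}).
$$
Since $D=\id+O(\ve)$, the operator $\mathcal T-1$ sends a family which is $O(\ve^k)$ to a family which is $O(\ve^{k+1})$. As $(X-1)^{e+1}$ divides $\chi$, we get
$$
\sum_i(a_i^+-a_i^-)u_i=\chi(\mathcal T)u+O(\ve^{2e+1})=O(\ve^{2e+1}).
$$
Now \eqref{eq:taylor} yields $D^{-m}W_{a^+}-D^{-m}W_{a^-}=\ve^{2e}[f,h]+o(\ve^{2e})$. Because $(D^m)'=1+O(\ve)$, the same formula holds for $W_{a^+}-W_{a^-}$.
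\end{proof}

\begin{lemma}\label{lm:product}
There is an absolute constant $C_2\in\mathbb N$ such that if $\ell,e\ge8$ and $f,h\in\cC(\ell,e)$, then $fh\in\cC(e^{C_2}\ell,\,8e)$.
\end{lemma}

\begin{proof}
A calculation gives $[y^{3-k},[y^k,f]]=y^3f''-(3-k)y^2f'+k(4-2k)yf$. Hence
$$
-4yf=[y^3,[1,f]]-2[y^2,[y,f]]+[y,[y^2,f]].
$$
We also have $2fh=[f,yh]-[yf,h]$. So $fh$ is a linear combination of six threefold brackets of $f$, $h$ and monomials of degree at most $3$. The statement follows from Lemmas \ref{lm:linear} and \ref{lm:bracket}.
\end{proof}

\begin{notation}
For integers $k\ge0$ and $S\ge1$ let $\cD(k,S)=\cC\big(8^{C_2(k+1)^2}S,\ 8^{k+1}\big)$.
\end{notation}

These sets increase with $k$ and $S$. They are closed under real multiples and contain the functions of Lemma \ref{lm:linear}(iii). By Lemmas \ref{lm:linear} and \ref{lm:product},
\begin{equation}\label{eq:rules}
\cD(k,S_1)+\cD(k,S_2)\subset\cD(k,S_1+S_2),\qquad \cD(k,S)\cdot\cD(k,S)\subset\cD(k+1,S).
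\end{equation}
In particular, a product of at most $2^i$ elements of $\cD(k,S)$ lies in $\cD(k+i,S)$.

\section{A family of words parametrized by the sphere}

\begin{notation}
For a strictly monotone function $W$ on an interval $I=[y_-,y_+]$ we put
$$
\widehat W(y)=\frac{W(y)-W(y_-)}{W(y_+)-W(y_-)} .
$$
\end{notation}

This function does not change when $W$ is followed by an invertible affine map.

\begin{definition}
A spherical family of type $(P,\ell)$ on a compact interval $I\subset(0,\infty)$ is a family of words
$$
W_\lambda=U_{p_\ell,b_\ell(\lambda),w_\ell(\lambda)}\circ\dots\circ U_{p_1,b_1(\lambda),w_1(\lambda)},\qquad\lambda\in S^2,
$$
all defined on $I$. Here the exponents $p_j\le P$ are fixed, and the functions $b_j:S^2\to(0,1]$ and $w_j:S^2\to(0,\infty)$ are continuous.
\end{definition}

\begin{proposition}\label{pr:sphere}
There is an absolute constant $C_3$ with the following property. For every large $g$ there are points $0<y_-<y_1<\dots<y_N<y_+$, a spherical family $W_\lambda$ of type $(P,\ell)$ on $I=[y_-,y_+]$, and a number $\gamma>0$, such that:

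(i) $\log N\ge g^3\log^2g$ and $\log(P\ell)\le C_3\,g^2\log^2g$;

(ii) for every $\lambda\in S^2$ there are at least $N-7$ indices $k$ for which the values of $\widehat W_\lambda-\widehat W_{-\lambda}$ at $y_k$ and $y_{k+1}$ have opposite signs and moduli greater than $\gamma$.
\end{proposition}

\begin{proof}
{\it Step I. Representation of the formula.} Apply Proposition \ref{pr:formula} with $q=2\lceil\exp(g\log^2g)\rceil$, and put $N=q^n$. Let $P$ be the least integer for which the product $\Pi$ of the primes $p\le P$ exceeds $\Lambda^{2n+1}$. Chebyshev's estimate $P=O(\log\Pi)$ gives $P=O(n\log\Lambda)=O(g^6)$. The function
$$
f(y)=\Phi(y^{1/\Pi})
$$
has nonzero values of alternating signs at some points $0<y_1<\dots<y_N$. Choose $y_-\in(0,y_1)$ and $y_+>y_N$.

Let $k$ be an integer with $|k|<\Pi$. By the Chinese remainder theorem,
$$
\frac k\Pi=\sum_{p\le P,\ p\ \mathrm{prime}}\frac{j_p}{p}-J,\qquad j_p,J\in\Z,\quad 0\le j_p<p,\quad 0\le J\le P .
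$$
So $y^{k/\Pi}$ is a product of at most $2P^2$ of the functions
$$
y^{1/p}=\big(y\cdot y^{\frac1{2p}-1}\big)^2,\qquad y^{-1}=\big(y^{-1/2}\big)^2,
$$
which lie in $\cD(2,1)$. Thus the substitution $x=y^{1/\Pi}$ sends $\cF_0$ into $\cD(k_0,1)$ for some $k_0=O(\log g)$. By \eqref{eq:rules} it sends $\cF_i$ into $\cD(k_0+i\lceil\log_2(n+1)\rceil,\,q^i)$. Consequently the three functions
$$
f_i(y)=y^i(y-y_-)(y-y_+)f(y),\qquad i=0,1,2,
$$
lie in $\cD(k_1,S)$, where $k_1=O(g\log g)$ and $S=q^{g+2}(2gMq+1)^g$. Both $k_1^2$ and $\log S$ are $O(g^2\log^2g)$. Hence $f_0,f_1,f_2\in\cC(\ell_0,e)$ for some $e$ and some $\ell_0$ with $\log\ell_0=O(g^2\log^2g)$.

{\it Step II. The family.} Let $(A^i,B^i)$ represent $f_i$. For $r\in[-1,1]$ put $r_\pm=\max(\pm r,0)$ and
$$
V^i_r=A^i_{\ve r_-^{1/e}}\circ B^i_{\ve r_+^{1/e}} .
$$
One of the two factors is the identity. Therefore $V^i_r-V^i_{-r}=\ve^erf_i+o(\ve^e)$, uniformly in $r$. For $\lambda=(\lambda_0,\lambda_1,\lambda_2)\in S^2$ let $W_\lambda=V^0_{\lambda_0}\circ V^1_{\lambda_1}\circ V^2_{\lambda_2}$. This is a word of length $\ell\le6\ell_0$, with fixed exponents and with parameters continuous in $\lambda$. So (i) holds.

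Uniformly in $\lambda$ we have $W_\lambda=\id+O(\ve)$ and $W_\lambda-W_{-\lambda}=\ve^e\sum\lambda_if_i+o(\ve^e)$. Since the $f_i$ vanish at $y_\pm$, it follows that on $I$
\begin{equation}\label{eq:signal}
\widehat W_\lambda-\widehat W_{-\lambda}
=\ve^e\,(\lambda_0+\lambda_1y+\lambda_2y^2)\,\frac{(y-y_-)(y-y_+)}{y_+-y_-}\,f(y)+o(\ve^e).
\end{equation}

{\it Step III. The signs.} A nonzero polynomial of degree at most two does not vanish at three points. By compactness there is $\gamma_0>0$ such that, for every $\lambda\in S^2$, the inequality $|\lambda_0+\lambda_1y_k+\lambda_2y_k^2|<\gamma_0$ holds for at most two indices $k$. From the $N-1$ pairs $(y_k,y_{k+1})$ discard those which contain such a point; there are at most four. Discard also those across which the polynomial changes sign; there are at most two.

Fix a small $\ve>0$. By \eqref{eq:signal} the remaining pairs satisfy (ii), for some $\gamma>0$ independent of $\lambda$. Finally replace $b_j$ by $\max(b_j,\eta)$ and $w_j$ by $w_j+\eta$. For small $\eta>0$ we obtain a spherical family, and (ii) still holds with $\gamma/2$ in place of $\gamma$.
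\end{proof}

\section{Li\'enard systems attached to a spherical family}

In this section we fix a spherical family $W_\lambda$ of type $(P,\ell)$ on $I$. We work with the systems
\begin{equation}\label{eq:kappa}
\dot x=y-F_\lambda(x),\qquad \dot y=-\kappa x\qquad(\kappa>0).
\end{equation}
The substitution $y=\sqrt\kappa\,\tilde y$, $t=\tilde t/\sqrt\kappa$ brings \eqref{eq:kappa} to the form $(S_F)$ with $F=F_\lambda/\sqrt\kappa$.

The graph of $F_\lambda$ will have one narrow peak in $0<x<1$ for each letter of $W_\lambda$, and a much wider peak at $x=1$. An orbit starting on the positive $y$-axis near the origin passes over the narrow peaks and turns at the wide one. It then comes back under the graph.

\subsection{The polynomials $F_\lambda$}

Let $x_j=j/(\ell+1)$ for $|j|\le\ell+1$. Let $L_j$ be the Lagrange polynomials of these $2\ell+3$ nodes. Thus $L_j(x_j)=1$, $L_j$ vanishes at the other nodes, $L_{-j}(x)=L_j(-x)$ and $\sum L_j=1$. For $\delta>0$ put
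$$
\sigma_j=\frac{x_j\,b_j(\lambda)}{\delta^2\,w_j(\lambda)}\;\kappa(x-x_j)\qquad(1\le j\le\ell),
$$
$$
G_\lambda(x)=\kappa^2L_0^{2P+2}+\sum_{j=1}^{\ell}\frac{\delta}{b_j}\big(1-b_j+\sigma_j^{2p_j}\big)L_j^{2P+2}+\kappa^2(x-1)^2L_{\ell+1}^{2P+2},
$$
$$
F_\lambda(x)=-G_\lambda(x)-G_{-\lambda}(-x).
$$
We shall first fix a small $\delta$ and then let $\kappa\to\infty$.

\begin{lemma}\label{lm:F}
(i) The polynomial $F_\lambda$ depends continuously on $\lambda$ and has degree at most $d_0=(2P+2)(2\ell+3)$. It satisfies $F_\lambda\le0$, $F_\lambda'(0)=0$ and $F_{-\lambda}(x)=F_\lambda(-x)$.

(ii) Let $\kappa\to\infty$ with $\delta$ fixed. As a polynomial in $\sigma_j$, $F_\lambda$ tends to $-\delta(1-b_j+\sigma_j^{2p_j})/b_j$. As a polynomial in $s=\kappa(x-1)$, it tends to $-s^2$. The convergence of the coefficients is uniform in $\lambda$.

(iii) Let $\rho(x)$ be the distance from $x$ to $\{x_1,\dots,x_{\ell+1}\}$. There is $c_\delta>0$, independent of $\kappa$ and $\lambda$, such that $-F_\lambda(x)\ge c_\delta\,\kappa^2\rho(x)^2$ whenever $0\le x\le1$ and $\kappa\rho(x)\ge1$.
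\end{lemma}

\begin{proof}
We can write $-F_\lambda=\sum_{|i|\le\ell+1}E_iL_i^{2P+2}$. Here the $E_i$ are nonnegative polynomials in $x$ of degree at most $2P$, with coefficients $O(\kappa^{2P})$.

(i) The summand with $i=0$ is even, and the others vanish at $0$ to order at least $2P+2$. So $F_\lambda'(0)=0$. The other assertions are clear.

(ii) At distance $O(1/\kappa)$ from $x_j$ we have $L_j\to1$, while the summands with $i\ne j$ are $O(\kappa^{2P}\kappa^{-2P-2})$.

(iii) At every $x$ some index $i$ satisfies $|L_i(x)|\ge1/(2\ell+3)$. Under the stated conditions every $E_i(x)$ is at least a fixed positive multiple of $\kappa^2\rho(x)^2$.
\end{proof}

\subsection{The passage over the peaks and the turn}

In the coordinates $(s,y)$ and the time $\kappa t$, the systems \eqref{eq:kappa} converge on compact sets, as $\kappa\to\infty$, to
\begin{equation}\label{eq:turn}
\dot s=y+s^2,\qquad \dot y=-1 .
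\end{equation}
With $\xi=1/s$ the orbits of \eqref{eq:turn} satisfy $dy/d\xi=1/(1+\xi^2y)$, an equation which is regular at $\xi=0$. So for each $y_0$ there is one orbit coming from $s=-\infty$ with limit height $y_0$, and it depends analytically on $y_0$.

Consider the orbit with $y_0=0$. On $-1/2\le\xi\le0$, as long as $-1\le y\le0$, we have $1\le dy/d\xi\le4/3$. Hence this orbit crosses the line $s=-2$ from left to right at a height in $[-2/3,-1/2]$. It cannot reach $s=0$, where we would have $\dot s=y<0$. In the strip $-2\le s\le0$ we have $\dot s\le y+4$, and $y\to-\infty$. So the orbit returns to $s=-2$. The first return is transversal, because $\dot s=0$ implies $\ddot s=-1$, which gives a strict local maximum of $s$. In particular the return takes place at a height less than $-4$.

It follows that for $y_0$ near $0$ the height $\Theta(y_0)$ of this return is an analytic function, with $\Theta(0)<-4$ and $\Theta'(0)\ne0$. We fix a compact interval $J\subset(-\infty,-4)$ which contains $\Theta(0)$ in its interior, and we put $x_*=1-2/\kappa$.

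\begin{lemma}\label{lm:upper}
Let $\delta$ be small and fixed. For large $\kappa$, all $\lambda\in S^2$ and all $Y\in I$, the orbit of \eqref{eq:kappa} starting at $(0,\delta Y)$ crosses the line $x=x_*$ transversally to the right, and then transversally to the left, without leaving $x>0$. As $\kappa\to\infty$, the height of the second crossing tends to $\Theta(\delta W_\lambda(Y))$, uniformly in $\lambda$ and $Y$.
\end{lemma}

\begin{proof}
As long as $y>F_\lambda(x)$, the orbit is a solution of $dy/dx=-\kappa x/(y-F_\lambda(x))$. Take a large number $T$. Divide $[0,1-T/\kappa]$ into the zones $|x-x_j|\le T/\kappa$, $1\le j\le\ell$, and the complementary gaps.

In the gaps, if $|y|\le1$, Lemma \ref{lm:F}(iii) gives $y-F_\lambda\ge\frac12c_\delta\kappa^2\rho^2$. So the total variation of $y$ over the gaps is at most
$$
\int_{\rho\ge T/\kappa}\frac{2\,dx}{c_\delta\,\kappa\,\rho(x)^2}=O(1/T),
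$$
uniformly in $\kappa$ and $\lambda$.

In zone $j$ use the variables $\sigma_j$ and $\eta=y/\delta$. The equation becomes
$$
\frac{d\eta}{d\sigma_j}=-\frac{x}{x_j}\cdot\frac{w_j}{b_j\eta-b_jF_\lambda/\delta}.
$$
By Lemma \ref{lm:F}(ii) it converges, on compact subsets of $\{\eta>0\}$, to the equation \eqref{eq:elem} with parameters $p_j,b_j,w_j$. The interval covered by $\sigma_j$ does not depend on $\kappa$, and it exhausts $\R$ as $T\to\infty$.

The solutions which define $W_\lambda$ on $I$ stay in one compact subset of $(0,\infty)$. For small $\delta$ they correspond to $0<y<1/2$. By continuous dependence, applied zone after zone, the orbit reaches $s=-T$ at a height $h$ such that
$$
\lim_{T\to\infty}\ \limsup_{\kappa\to\infty}\ \sup_{\lambda,Y}\,|h-\delta W_\lambda(Y)|=0 .
$$
From $s=-T$ on, the orbit is approximated on bounded time intervals by the orbit of \eqref{eq:turn} through $(-T,h)$. The limit height of the latter at $s=-\infty$ is $h+O(1/T)$, and its two crossings of $s=-2$ are transversal. Letting $\kappa\to\infty$ and then $T\to\infty$ we obtain the lemma.
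\end{proof}

\subsection{The return under the graph}

On the way back, neighbouring orbits are contracted very strongly. We do not estimate this contraction. We only bound its distortion.

\begin{lemma}\label{lm:lower}
There is a constant $C$, depending only on $d_0$ and $J$, with the following property. Let $\delta$ be fixed and let $\kappa$ be large. For all $\lambda$ and all $h\in J$, the orbit of \eqref{eq:kappa} through $(x_*,h)$ moves to the left and meets the negative $y$-axis transversally, at a height $\Psi(h)$. On $J$ we have $\Psi'>0$ and $|\Psi''/\Psi'|\le C$.
\end{lemma}

\begin{proof}
We write $F=F_\lambda$, and $C$ denotes various constants depending only on $d_0$ and $J$. Use the independent variable $\tau=\kappa(x_*^2-x^2)/2$, and put $v=F-y$. As long as $v>0$,
\begin{equation}\label{eq:loewner}
\frac{dy}{d\tau}=-\frac1v,\qquad \frac{dv}{d\tau}=F_\tau+\frac1v,\qquad\mbox{where}\quad F_\tau=-\frac{F'(x)}{\kappa x}.
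\end{equation}
Since $F(x_*)\to-4$, we have $v(0)\ge1/C$. The function $v$ increases whenever $1/v>|F_\tau|$. Therefore
\begin{equation}\label{eq:vbound}
\frac1{v(\tau)}\le\max\Big(\frac1{v(0)},\ \sup_{[0,\tau]}|F_\tau|\Big).
\end{equation}
As $F'(0)=0$, the quotient $F'(x)/x$ is a polynomial. So $v$ is bounded away from zero, and the orbit reaches $x=0$ transversally, with $y<0$.

Put $\omega(\tau)=\int_0^\tau v^{-2}\,d\tau$. We claim that
\begin{equation}\label{eq:claim}
|F_\tau|\le C\big(1+\sqrt{\omega(\tau)}\,\big).
\end{equation}
For $x\ge1-3/\kappa$ we have $|F_\tau|\le7$ by Lemma \ref{lm:F}(ii). Let $x\le1-3/\kappa$. Then $1/2\le\tau\le\kappa(x_*-x)$. The orbit has passed under the graph with $y$ decreasing, and $F\le0$. Hence $|F|\le|y(\tau)|$ on $[x,x_*]$. We distinguish two cases.

{\bf Case $x\ge1/2$.} Markov's inequality for polynomials gives $|F'(x)|\le2d_0^2|y(\tau)|/(x_*-x)$.

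{\bf Case $x\le1/2$.} All norms on the space of polynomials of degree at most $d_0$ with $F'(0)=0$ are equivalent. Hence $|F'(x)/x|\le C\max_{[1/2,\,3/4]}|F|\le C|y(\tau)|$.

In both cases $|F_\tau|\le C|y(\tau)|/\tau$. By \eqref{eq:loewner} and the Cauchy--Schwarz inequality, $|y(\tau)|\le|h|+\sqrt{\tau\,\omega(\tau)}$. This proves \eqref{eq:claim}. Since $\omega$ is increasing, \eqref{eq:vbound} now gives $1/v\le C(1+\sqrt\omega)$.

The variational equation of \eqref{eq:loewner} yields $\partial y/\partial h=e^{-\omega(\tau)}$. Thus $\Psi'=e^{-\omega(\tau_1)}>0$, where $\tau_1=\kappa x_*^2/2$. Differentiating once more,
$$
\Big|\frac{\Psi''}{\Psi'}\Big|=\int_0^{\tau_1}\frac{2e^{-\omega}}{v^3}\,d\tau
=\int_0^{\omega(\tau_1)}\frac{2e^{-\omega}}{v}\,d\omega
\le2C\int_0^\infty(1+\sqrt\omega)\,e^{-\omega}\,d\omega .\qedhere
$$
\end{proof}

\begin{proposition}\label{pr:half}
For every $\gamma>0$ there are $\delta,\kappa>0$ with the following property. For all $\lambda\in S^2$ and $Y\in I$, the orbit of \eqref{eq:kappa} starting at $(0,\delta Y)$ passes through the half-plane $x>0$ and meets the negative $y$-axis transversally, at a height $R_\lambda(Y)$. The function $R_\lambda(Y)$ is continuous in $(\lambda,Y)$, is analytic and strictly monotone in $Y$, and satisfies
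$$
|\widehat R_\lambda-\widehat W_\lambda|<\gamma/2\qquad\mbox{on } I .
$$
\end{proposition}

\begin{proof}
The existence of $R_\lambda$ follows from Lemmas \ref{lm:upper} and \ref{lm:lower}. Its regularity and monotonicity follow from transversality. By Lemma \ref{lm:upper}, for each small $\delta$ we can take $\kappa$ so large that $R_\lambda=\Psi\circ h_\lambda$, where
$$
h_\lambda(Y)=\Theta(0)+\delta\,\Theta'(0)W_\lambda(Y)+O(\delta^2).
$$
By Lemma \ref{lm:lower} and Taylor's formula,
$$
R_\lambda(Y)=\Psi(\Theta(0))+\delta\,\Theta'(0)\,\Psi'(\Theta(0))\,\big(W_\lambda(Y)+O(\delta)\big).
$$
The implied constants do not depend on $\delta,\kappa,\lambda,Y$. Since $W_\lambda(y_+)-W_\lambda(y_-)$ has a positive minimum on $S^2$, we get $\widehat R_\lambda=\widehat W_\lambda+O(\delta)$. It remains to take $\delta$ small.
\end{proof}

\section{The lower bound for the number of limit cycles}

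\begin{theorem}[The main theorem]\label{th:main}
There is a constant $c>0$ such that for every sufficiently large integer $d$ there is a real monic polynomial $F$ of degree $d$, with $F(0)=0$, for which the system
$$
\dot x=y-F(x),\qquad\dot y=-x
$$
has at least $\exp\big(c\,(\log d)^{3/2}/\log\log d\big)$ limit cycles. In particular $L(d)/d^{\,q}\to\infty$ as $d\to\infty$, for every fixed $q$.
\end{theorem}

\begin{proof}
{\it Step I. Choice of the system.} For large $g$ take the family $W_\lambda$ and the number $\gamma$ of Proposition \ref{pr:sphere}. Then take $\delta$ and $\kappa$ as in Proposition \ref{pr:half}.

The change $(x,t)\mapsto(-x,-t)$ turns the system \eqref{eq:kappa} with parameter $\lambda$ into the system with parameter $-\lambda$. So the backward orbit of $(0,\delta Y)$ passes through $x<0$ and meets the negative $y$-axis at the height $R_{-\lambda}(Y)$. Hence the orbit of $(0,\delta Y)$ is periodic whenever $Y$ is a zero of
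$$
\Delta_\lambda(Y)=R_\lambda(Y)-R_{-\lambda}(Y).
$$
The map $\lambda\mapsto(\Delta_\lambda(y_-),\Delta_\lambda(y_+))$ from $S^2$ to $\R^2$ is continuous and odd. By the Borsuk--Ulam theorem it vanishes at some $\lambda$. We fix this $\lambda$.

{\it Step II. The limit cycles.} The functions $R_\lambda$ and $R_{-\lambda}$ agree at both ends of $I$. Therefore
$$
\Delta_\lambda=\big(R_\lambda(y_+)-R_\lambda(y_-)\big)\,\big(\widehat R_\lambda-\widehat R_{-\lambda}\big).
$$
The first factor is a nonzero constant. The second differs from $\widehat W_\lambda-\widehat W_{-\lambda}$ by less than $\gamma$. By Proposition \ref{pr:sphere}(ii), $\Delta_\lambda$ has opposite signs at the ends of at least $N-7$ of the intervals $[y_k,y_{k+1}]$.

So $\Delta_\lambda$ has at least $N-7$ zeros. They are isolated, because $\Delta_\lambda$ is analytic and not identically zero. Each gives an isolated periodic orbit which meets the positive $y$-axis only once. We obtain $N-7$ distinct limit cycles.

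These strict changes of sign persist under small changes of the coefficients. For any $d>d_0$ we may thus add $\eta x^d$ to $F_\lambda$, with $\eta>0$ small, and keep at least $N-7$ limit cycles. We bring the system to the form $(S_F)$. A translation of $y$ makes $F(0)=0$, and a homothety of the plane makes $F$ monic.

{\it Step III. The degree.} By Lemma \ref{lm:F}(i) and Proposition \ref{pr:sphere}(i),
$$
\log d_0\le C_4\,g^2\log^2g,\qquad \log N\ge g^3\log^2g,
$$
where $C_4$ is an absolute constant. Given a large $d$, choose
$$
g=\left\lfloor\frac{\sqrt{\log d}}{2\sqrt{C_4}\,\log\log d}\right\rfloor .
$$
Then $\frac13\log\log d\le\log g\le\log\log d$. Hence $d_0<d$, and
$$
\log(N-7)\ge c\,\frac{(\log d)^{3/2}}{\log\log d}
$$
for an absolute constant $c>0$. This proves the theorem, and with it \eqref{eq:main}.
\end{proof}

\begin{remark}
The theorem is asymptotic and gives no information in low degrees. It also leaves open the true order of growth of $L(d)$. In particular, we do not know whether $L(d)$ is bounded above by $\exp((\log d)^C)$ for some constant $C$.
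\end{remark}

\end{document}
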